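# Geodesic axes and rational translation lengths in the free factor complex

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every fully irreducible element of $\mathrm{Out}(F_N)$, $N\ge3$, has a power that translates a bi-infinite geodesic of the free factor complex. Hence every element of $\mathrm{Out}(F_N)$ has rational stable translation length on this complex. The main step is a finiteness theorem that replaces the tight geodesics of the curve complex. We also show that any two boundary points are joined by a geodesic, and that distant pairs of vertices have finite coarse stabilisers.

## 1. Introduction

The *stable translation length* of a graph automorphism $g$ is $\tau(g)=\lim d(v,g^nv)/n$. An *axis* of $g$ is a bi-infinite geodesic edge path along which $g$ translates nontrivially. If $g^k$ has an axis, then $k\tau(g)\in\mathbb Z$.

Let $F$ be a free group of rank $N\ge3$. Let $\mathcal X$ be either the free factor graph of $F$ or the graph of nonempty proper free factor systems. In both graphs, edges have length one and are given by inclusion up to conjugacy.

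### Previous results

In a hyperbolic group, every element of infinite order has a power with an axis in the Cayley graph (Gromov; Delzant [De]). Bywaters [By, Theorem 3.1] adapted Delzant's argument to loxodromic automorphisms of arbitrary locally finite hyperbolic graphs. Without local finiteness the statement can fail, and translation lengths can be irrational.

For the curve graph, Bowditch [Bo] proved that a uniform power of every pseudo-Anosov class has an axis. He used the tight geodesics of Masur and Minsky, and Webb [We] later gave a combinatorial proof. Rationality is also known for extension graphs of right-angled Artin groups [BSS], and for crossing and contact graphs [Ge].

Bestvina and Feighn [BF1] proved that the free factor graph is hyperbolic. They showed that its loxodromic elements are exactly the fully irreducible ones, and that these satisfy the WPD condition. Two distant vertices have finite common stabiliser [CFKM, Proposition 2.3]. Handel and Mosher [HM1, HM2] proved quantitative bounds on translation lengths, chiefly for the free splitting complex. In [HM2] they point out that their methods use only quasigeodesics. They pose the problem of finding analogues of Bowditch's theorem, including axes for powers of fully irreducible elements in the complex of free factor systems.

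To my knowledge, neither the existence of these axes nor the rationality of translation lengths on $\mathcal X$ was known in any rank $N\geq 3$.

### New results

A finitely generated subgroup of $\mathrm{Out}(F)$ is *convex cocompact* if its orbit map to $\mathcal X$ is a quasi-isometric embedding.

**Theorem A.**

1. Every fully irreducible $\phi\in\mathrm{Out}(F)$ has a positive power with an axis in $\mathcal X$.
2. Every element of $\mathrm{Out}(F)$ has rational stable translation length on $\mathcal X$.
3. If $H\le \mathrm{Out}(F)$ is convex cocompact, there is $k\geq1$ such that $h^k$ has an axis in $\mathcal X$ for every $h\in H$ of infinite order.

We work in an auxiliary graph $\mathcal P$. Its vertices are the conjugacy classes of rank one free factors. Two are adjacent if they have representatives in a common proper free factor. From now on, $d$ and the closed balls $B(x,r)$ refer to $\mathcal P$. We will see that $d_{\mathcal X}=2d$ on the vertices of $\mathcal P$.

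**Theorem B.** Let $r\ge0$ be an integer, and let $o,x,y$ be vertices of $\mathcal P$ with $d(o,x),d(o,y)\ge2r+3$. There is a finite set $E$ of vertices with the following property. If $v_0,\dots,v_k$ is a geodesic with $v_0\in B(x,r)$, $v_k\in B(y,r)$ and $v_i\in B(o,r)$, then some vertex of $E$ is adjacent to both $v_{i-1}$ and $v_{i+1}$.

**Theorem C.**

1. Any two distinct points of $\partial\mathcal X$ are joined by a bi-infinite geodesic.
2. If $d(x,y)\ge2r+5$, then only finitely many $g\in\mathrm{Out}(F)$ satisfy both $d(x,gx)\le r$ and $d(y,gy)\le r$.

Unlike Bowditch, we do not obtain constants depending only on the rank. The exponent in Theorem A depends on $\phi$ or $H$, and Theorem C(2) is a non-uniform form of acylindricity. We do not treat the relative complexes or the free splitting complex of [HM2].

### Method

The argument in [By, §3] forces geodesics through a periodic family of finite sets. It then uses an invariant lexicographic order to select finitely many of them, which the automorphism must permute. There the finite sets are balls. In $\mathcal P$ balls are infinite, and Theorem B supplies the finite sets instead.

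To prove Theorem B, we take a limit lamination of vertices that cannot be shortened, in the spirit of the Kobayashi–Luo argument for curve graphs. From this lamination we construct one fixed vertex that replaces infinitely many of them.

## 2. Preliminaries

### Splittings

A *splitting* of a group is an action on a simplicial tree with no inversions and no global fixed point. It is *free* if its edge stabilisers are trivial. A family of elements and subgroups of $A$ is *separable in $A$* if all its members are elliptic in one free splitting of $A$.

We use the usual refinement construction. If a vertex stabiliser has a splitting in which all incident edge stabilisers are elliptic, then that vertex can be replaced equivariantly by the splitting.

**Lemma 2.1.** Distinct vertices $a,b$ of $\mathcal P$ are adjacent if and only if $\{a,b\}$ is separable in $F$. Moreover, $d_{\mathcal X}(a,b)=2d(a,b)$ for all vertices $a,b$ of $\mathcal P$.

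*Proof.* Adjacent vertices are clearly separable. Conversely, suppose $a,b$ are elliptic in a free splitting. If they are conjugate into the same vertex group, they are adjacent. Otherwise suitable representatives generate a rank two free factor, which is proper because $N\ge3$.

The graph $\mathcal X$ is the comparability graph of a poset whose minimal elements are the vertices of $\mathcal P$. By the first paragraph, two distinct minimal elements have a common upper bound exactly when they are adjacent in $\mathcal P$. A geodesic of $\mathcal X$ between minimal elements goes alternately up and down. Each of its local minima can be replaced by a minimal element. The formula follows. ∎

Thus $\mathcal P$ is equivariantly quasi-isometric to $\mathcal X$, and it is hyperbolic by [BF1].

### Laminations

Fix a basis of $F$, with Cayley tree $T_F$. For a nontrivial finitely generated $A\le F$, let $T_A\subset T_F$ be its minimal subtree. A *line* is an unordered pair of distinct points of $\partial F$, identified with a geodesic of $T_F$. The subgroup $A$ *carries* a line if some translate of the line lies in $T_A$.

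The following facts about finitely generated subgroups are standard consequences of the theory of core graphs [St].

- The lines carried by $A$ form a closed set.
- $\partial A\cap\partial A'=\partial(A\cap A')$.
- Intersections of free factors are free factors.
- A free factor $A$ is malnormal, and $T_A\cap gT_A$ has uniformly bounded diameter for $g\notin A$.

A *lamination* $\Lambda$ is a nonempty closed $F$-invariant set of lines, called *leaves*. Every lamination contains a minimal one. A minimal lamination is *periodic* if it contains the axis of a nontrivial element of $F$. A *$\Lambda$-word* is the label of a finite subpath of a leaf, read in either direction.

Represent a vertex $a$ of $\mathcal P$ by a cyclically reduced word, of length $|a|$. Let $|a|_\Lambda$ be the greatest length of a $\Lambda$-word that is a subword of a cyclic permutation of $a$. In particular, $|a|_\Lambda\le|a|$.

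**Lemma 2.2.** If $|u_n|\to\infty$, then $|u_n|_\Lambda\to\infty$ along a subsequence, for some minimal lamination $\Lambda$.

*Proof.* Centre each word $u_n$ at its middle, and pass to a bi-infinite limit word. Take a minimal lamination in the orbit closure of a line with this label. ∎

**Until the end of Proposition 5.1, fix a minimal lamination $\Lambda$.** Let $A$ be a free factor of least rank that carries a leaf, allowing $A=F$. By minimality it carries every leaf. Let $\Lambda_A$ be the set of leaves contained in $T_A$.

**(F1)** *Every free factor that carries a leaf contains a conjugate of $A$.* Indeed, its intersection with a suitable conjugate of $A$ is a free factor carrying that leaf.

**(F2)** *$\Lambda_A$ is minimal under $A$.* Let $\Lambda'\subset\Lambda_A$ be nonempty, closed and $A$-invariant. Only finitely many translates of $T_A$ contain a given edge, so $F\Lambda'$ is closed and equals $\Lambda$. Malnormality gives $\Lambda'=\Lambda_A$.

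A minimal free splitting of $A$ is obtained by collapsing an invariant forest in a tree with a free cocompact $A$-action. The image of a line of $A$ is called its *realisation*. Realisations do not depend on these choices, and they commute with further collapses. If the realisation is a single vertex, the line lies in the boundary of that vertex's stabiliser. Collapsing all edge orbits but one and applying (F1), we obtain:

**(F3)** *In a minimal free splitting of $A$, every leaf of $\Lambda_A$ crosses an edge in every orbit.*

### Results quoted on $\mathbb R$-trees

Suppose $A$ has rank at least two. Let $\overline{cv}(A)$ be the space of nontrivial minimal very small actions of $A$ on $\mathbb R$-trees. Arc stabilisers in these trees are trivial or cyclic. The space contains all minimal free splittings and is projectively compact [CM, CL].

The dual lamination of $T\in\overline{cv}(A)$ is
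$$L(T)=\bigcap_{\epsilon>0}\overline{\big\{\{g^{-\infty},g^{\infty}\}: g\in A\setminus\{1\},\ \|g\|_T<\epsilon\big\}}.$$
A *current* is an $A$-invariant Radon measure on the space of lines of $A$.

**(T1)** [KL1; KL2, Theorem 1.1] There is a continuous pairing $\langle T,\mu\rangle$ of trees and currents, homogeneous in $T$. It vanishes if and only if $\operatorname{supp}\mu\subset L(T)$. For a free splitting with unit edges, it is the sum, over representatives $e$ of the edge orbits, of the measure of the set of lines crossing $e$.

**(T2)** [LL, CHL] If $T$ has dense orbits, then its arc stabilisers are trivial. Moreover, there is an equivariant map $Q:\partial A\to\overline T\cup\partial T$ such that $Q(\xi)=Q(\eta)\in\overline T$ whenever $\{\xi,\eta\}\in L(T)$. Here $\overline T$ is the metric completion.

**(T3)** [Le, GL] If $T$ does not have dense orbits, it has an equivariant 1-Lipschitz collapse onto a nontrivial minimal simplicial metric tree with trivial or cyclic edge stabilisers.

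**(T4)** [Gu, Theorem 5.1 and Corollary 5.2] Let a finitely generated group act minimally and nontrivially, with trivial arc stabilisers, on an $\mathbb R$-tree that is not a line. Given finitely many elliptic subgroups, the group has a splitting over a cyclic (possibly trivial) subgroup in which they are all elliptic.

## 3. Two lemmas on splittings

Let $\sim$ be the equivalence relation on the set of endpoints of leaves of $\Lambda_A$ generated by $\xi\sim\eta$ for $\{\xi,\eta\}\in\Lambda_A$.

**Lemma 3.1.** Suppose $\Lambda$ is not periodic, and $\Lambda_A\subset L(T)$ for some $T\in\overline{cv}(A)$. Let $\mathcal K$ be a finite family of finitely generated subgroups of $A$, each preserving a $\sim$-class. Then $A$ has a splitting with trivial or cyclic edge stabilisers in which every member of $\mathcal K$ is elliptic.

*Proof.* Suppose first that $T$ has dense orbits. By (T2), the map $Q$ is constant on each $\sim$-class, with value in $\overline T$. So each $K\in\mathcal K$ fixes a point of $\overline T$. All its elements are therefore elliptic in $T$. Being finitely generated, $K$ fixes a point of $T$. The tree $T$ is not a line, because $A$ is nonabelian free and arc stabilisers are trivial. Now apply (T4).

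Otherwise, let $Z$ be the simplicial collapse given by (T3). Then $\Lambda_A\subset L(T)\subset L(Z)$. The vertex stabilisers $A_v$ of $Z$ are finitely generated and fall into finitely many conjugacy classes. Elements of sufficiently small translation length in $Z$ are elliptic. Hence every leaf of $\Lambda_A$ has both endpoints in some $\partial A_v$.

An endpoint of a leaf cannot lie in $\partial A_v\cap\partial A_w$ with $v\ne w$. If it did, it would be fixed by a nontrivial element $c$ of the cyclic group $A_v\cap A_w$. Translates of the leaf would then converge to the axis of $c$, making $\Lambda$ periodic.

So each endpoint determines a unique vertex of $Z$. This assignment is equivariant and constant on $\sim$-classes. Each $K\in\mathcal K$ therefore fixes a vertex. ∎

The next lemma is a relative form of the Shenitzer–Swarup theorem on cyclic splittings of free groups. Compare [BF2, Lemma 4.1].

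**Lemma 3.2.** Suppose $A$ has rank at least two, and let $Z$ be a splitting of $A$ with trivial or cyclic edge stabilisers. There is $b\in A\setminus\{1\}$, depending only on $Z$, with the following property. If a family $\mathcal K$ of subgroups is separable in $A$ and its members are elliptic in $Z$, then $\mathcal K\cup\{b\}$ is separable in $A$.

*Proof.* We may assume that $Z$ is minimal and has one orbit of edges. If $Z$ is free, take any nontrivial elliptic element $b$. Otherwise, let $b$ generate an edge stabiliser.

Let $S$ be a free splitting in which the members of $\mathcal K$ are elliptic. We may assume that $b$ is hyperbolic in $S$. Then each edge stabiliser $A_e$ of $Z$ has an axis $\mathrm{Ax}(e)\subset S$. Each vertex stabiliser $A_v$ is finitely generated, so it acts cocompactly on its minimal subtree $S_v\subset S$. This subtree contains $\mathrm{Ax}(e)$ for every edge $e$ at $v$.

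Fix an edge $\varepsilon$ of $S$ lying on one of these axes. The pairs $(v,\varepsilon')$, with $\varepsilon'$ an edge of $S_v$, form finitely many $A$-orbits. Since $\varepsilon$ has trivial stabiliser, only finitely many $S_v$ contain $\varepsilon$. The edges $e$ with $\varepsilon\subset\mathrm{Ax}(e)$ therefore form a nonempty finite forest in $Z$. Choose a vertex $v$ of valence one in this forest, and let $e$ be its edge.

Collapse all edges of $S_v$ outside $A_v\varepsilon$. This gives a one-edge free splitting $S'$ of $A_v$. If $e'$ is an edge at $v$, $h\in A_v$ and $h\varepsilon\subset\mathrm{Ax}(e')$, then $h^{-1}e'=e$. There are two consequences.

- If $e'\notin A_ve$, then $A_{e'}$ is elliptic in $S'$.
- The edges of $A_v\varepsilon$ on $\mathrm{Ax}(e)$ form a single $A_e$-orbit. So a generator of $A_e$ translates by exactly one edge in $S'$.

Hence $A_v=A'*A_e$, where $A'$ is a vertex stabiliser of $S'$. The group $A'$ is nontrivial. Otherwise $A_v=A_e$, and $e$ would be the only edge of $Z$ at $v$, contradicting minimality.

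In the free splitting $A'*A_e$, all stabilisers of edges at $v$ are elliptic. So is every subgroup of $A_v$ that is elliptic in $S$. Refine $Z$ at $v$ by this splitting, and collapse the old edges. The result is a free splitting of $A$ in which $b$ and all members of $\mathcal K$ are elliptic. ∎

## 4. Transitions

Call a sequence $(a_n)$ of vertices of $\mathcal P$ a **$\Lambda$-transition** if $|a_n|_\Lambda$ is bounded and $a_n$ has a neighbour $u_n$ with $|u_n|_\Lambda\to\infty$.

The lengths $|a_n|$ need not be bounded. The next proposition nevertheless produces neighbours of $a_n$ from data that do not depend on $n$.

**Proposition 4.1.** Let $(a_n)$ be a $\Lambda$-transition. After passing to a subsequence, one of the following holds.

**(I)** The family $\{a_n,A\}$ is separable in $F$ for every $n$.

**(II)** The lamination $\Lambda$ is not periodic, and $\Lambda_A\subset L(T)$ for some $T\in\overline{cv}(A)$. Moreover, there is a finite family $\mathcal K$ of finitely generated subgroups of $A$ such that:

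- (a) each member of $\mathcal K$ preserves a $\sim$-class;
- (b) $\mathcal K$ is separable in $A$;
- (c) if $b\in A$ and $\mathcal K\cup\{b\}$ is separable in $A$, then $\{a_n,b\}$ is separable in $F$ for every $n$.

*Proof.* We may assume that $\{a_n,A\}$ is not separable for any $n$, and we prove (II). We pass to subsequences freely.

### Step 1. Folding

A *labelled graph* is a finite graph with a combinatorial map to the rose $T_F/F$. It *reads* a word if some edge path has that label. It is *marked* if it has no vertex of valence one and its map to the rose is a homotopy equivalence.

The vertices of valence at least three cut a marked graph into at most $3N-3$ *arcs*. A closed path with cyclically reduced label traverses the whole of each arc it enters. So does a bi-infinite path with reduced label.

By König's lemma, a labelled graph that reads arbitrarily long $\Lambda$-words reads a leaf. There are only finitely many labelled graphs of a given size. So for each $k$ there is $M(k)$ such that:

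$(*)$ *A labelled graph with at most $(3N-3)k$ edges that reads a $\Lambda$-word of length $M(k)$ reads a leaf.*

Choose positive integers $k_n\to\infty$ with $M(k_n)+2k_n\le|u_n|_\Lambda$.

**Claim.** There is a marked graph $G_n$ that reads a leaf, reads $a_n$ along a closed path, and has an arc containing a $\Lambda$-word of length at least $k_n-1$.

Let $F'$ be a proper free factor containing conjugates of $a_n$ and $u_n$. Its Stallings core graph $G'$ reads both words along closed paths. Make $G'$ into a marked graph by attaching, at one vertex, loops that spell a basis of a complementary free factor. Let $\sigma$ be a subpath of the closed path $u_n$ labelled by a $\Lambda$-word of length $|u_n|_\Lambda$.

Fold this marked graph to the rose, one pair of edges at a time [St]. Delete a terminal edge whenever one appears. All the resulting graphs are marked. They all read $a_n$ and $u_n$ along closed paths, because a closed path with cyclically reduced label cannot enter a terminal edge.

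For a graph $G$ in this sequence, let $m(G)$ be the greatest length of a subpath of the image of $\sigma$ whose interior vertices all have valence two.

One step lowers $m$ by at most two. To see this, let $\rho$ be such a subpath, and suppose we fold two edges running from $v$ to $w_1$ and $w_2$. Only the vertex obtained by identifying $w_1$ and $w_2$ can gain valence. The label of $\rho$ is reduced, so $v$ is not an interior vertex of $\rho$. If $w_i$ is an interior vertex, it is adjacent to $v$ along $\rho$, so it is the first or last interior vertex. It therefore suffices to remove the first and last edges of $\rho$.

On the rose, $m=1$. Let $G_n$ be the first graph in the sequence with $m(G_n)\le k_n$. Removing at most $k_n$ edges from each end of $\sigma$ leaves a concatenation of arcs of $G_n$, each of length at most $k_n$. By $(*)$, the union of these arcs reads a leaf.

If $G_n$ were the initial graph, these arcs would lie in $G'$. Then $F'$ would contain a conjugate of $A$ by (F1), and $\{a_n,A\}$ would be separable. So $G_n$ is not the initial graph, and $m(G_n)\ge k_n-1$. This proves the claim.

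### Step 2. Long and short arcs

Let $p_n:\widetilde G_n\to T_F$ be the equivariant label-preserving map. The lines of $\widetilde G_n$ with reduced label form a closed invariant set that contains a leaf. By minimality, every leaf has reduced label in $\widetilde G_n$. Thus $p_n$ maps it isometrically onto the same leaf in $T_F$.

Similarly, avoiding the lifts of a given arc is a closed invariant condition. So all leaves cross the same arcs of $G_n$. Call these the *$\Lambda$-arcs*. Their labels are $\Lambda$-words.

There are at most $3N-3$ such arcs. After passing to a subsequence, each is either *short*, of length at most a constant $k_*$, or *long*, of length at least $m_n$, where $m_n\to\infty$.

Since $|a_n|_\Lambda$ is bounded, we may assume that $a_n$ avoids all long arcs, and also the arc in the Claim.

Long arcs exist for all large $n$. Otherwise the arc in the Claim is not a $\Lambda$-arc. In the one-edge splitting dual to that arc, $a_n$ is elliptic and a vertex stabiliser carries a leaf. By (F1), this makes $\{a_n,A\}$ separable.

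It follows that $\Lambda$ is not periodic. Indeed, a periodic leaf would project to a closed path of fixed length crossing arcs of unbounded length. In particular, $A$ has rank at least two.

Every leaf crosses a long arc, so the union of the short arcs reads no leaf. By $(*)$, with $C=M(k_*)$:

$(**)$ *A subpath of a leaf in $G_n$ that avoids the long arcs has length at most $C$.*

### Step 3. A free splitting of $A$

Collapse everything in $\widetilde G_n$ except the lifts of long arcs, and regard each such lift as one edge of length one. This gives a free splitting $S_n$ of $F$ in which $a_n$ is elliptic. By $(**)$, every leaf is realised as a bi-infinite line in $S_n$.

Let $U_n\subset\widetilde G_n$ be the minimal $A$-subtree. By (F3), it is the union of the leaves of $\Lambda_A$. Hence it is a union of lifts of $\Lambda$-arcs, and $p_n(U_n)\subset T_A$. Its image $Y_n\subset S_n$ is a minimal free splitting of $A$. The translates of $Y_n$ cover $S_n$.

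If $Y_n$ and $gY_n$ share an edge, then $T_A\cap gT_A$ contains a segment of length $m_n$. For large $n$ this forces $g\in A$. So we may assume that the subtrees $gY_n$, for $gA\in F/A$, partition the edges of $S_n$. In particular, $Y_n$ has at most $3N-3$ orbits of edges under $A$.

We record an extension property.

$(\dagger)$ *Suppose $b\in A$ and all vertex stabilisers $A_v$ of $Y_n$ are elliptic in a free splitting $S$ of $A$. Then $\{a_n,b\}$ is separable in $F$.*

To prove it, form the bipartite graph on $F/A\sqcup V(S_n)$ in which $gA$ is joined to each vertex of $gY_n$. It is a tree, because the $gY_n$ are edge-disjoint subtrees covering $S_n$. (This is the skeleton construction of [Gu].) The vertex $A$ has stabiliser $A$, and its incident edge stabilisers are the groups $A_v$. The element $a_n$ fixes a vertex in $V(S_n)$. Refine at the vertex $A$ using $S$, and collapse the old edges. This gives the required free splitting of $F$.

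### Step 4. The family $\mathcal K$

The group $A$ acts freely on the oriented edges of $Y_n$. We may assume that the number $q$ of orbits is constant. Identify these edges with oriented lifts of long arcs in $U_n$.

Choose orbit representatives $e_1^n,\dots,e_q^n$ so that the segments $p_n(e_i^n)$ start in a fixed finite subset of $T_A$. Their lengths tend to infinity. We may therefore assume that $p_n(e^n_i)$ converges to a ray, with endpoint $\xi_i\in\partial A$.

A *turn* is a pair of distinct oriented edges of $Y_n$ that have the same initial vertex and lie on a common leaf of $\Lambda_A$. Put
$$D_n=\{(i,g,j): g\in A,\ (e_i^n,ge_j^n)\text{ is a turn}\}.$$
For such a triple, $(**)$ shows that the initial points of $p_n(e_i^n)$ and $gp_n(e_j^n)$ are at distance at most $C$. So $g$ lies in a finite set independent of $n$. We may assume that $D_n=D$ is constant.

If $(i,g,j)\in D$, then for every $n$ some leaf contains both $p_n(e_i^n)$ and $gp_n(e_j^n)$, pointing away from each other. Taking a limit gives
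$$\{\xi_i,g\xi_j\}\in\Lambda_A. \tag{1}$$

Define a graph $W$ with vertex set $A\times\{1,\dots,q\}$ by joining $(h,i)$ to $(hg,j)$ whenever $(i,g,j)\in D$. For every $n$, the bijection $(h,i)\mapsto he_i^n$ identifies $W$ with the graph of turns of $Y_n$. In other words, $W$ is the disjoint union of the Whitehead graphs of $\Lambda_A$ at the vertices of $Y_n$.

The group $A$ acts freely and cocompactly on $W$. So there are finitely many orbits of components, and their stabilisers are finitely generated. Let $\mathcal K$ consist of the stabilisers of one component from each orbit.

By (1), the equivariant map $(h,i)\mapsto h\xi_i$ sends each component into one $\sim$-class. This proves (a).

The oriented edges in one component have a common initial vertex in $Y_n$. So every member of $\mathcal K$ is elliptic in $Y_n$. This proves (b).

### Step 5. Proof of (c)

Let $S$ be a free splitting of $A$ in which $b$ and all members of $\mathcal K$ are elliptic. By $(\dagger)$, it suffices to show that each vertex stabiliser $A_v$ of $Y_n$ is elliptic in $S$.

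Suppose that $A_v$ is not, and let $S_v\subset S$ be its minimal subtree. The stabiliser of each component of $W$ at $v$ is a subgroup of $A_v$ that is elliptic in $S$. It therefore fixes a vertex of $S_v$. Choose these vertices $A_v$-equivariantly.

Refine $Y_n$ at $v$ by $S_v$, attaching all the edges of each component at its chosen vertex. The result is a minimal free splitting of $A$. Consecutive old edges on a leaf form a turn, so they are still adjacent. Thus no leaf of $\Lambda_A$ crosses a new edge. This contradicts (F3).

### Step 6. The tree $T$

Apply the Krylov–Bogolyubov theorem to the subshift coding $\Lambda_A$ in a basis of $A$. It gives a nonzero current $\mu$ supported in $\Lambda_A$. By (F2), its support is all of $\Lambda_A$.

The map $p_n:U_n\to T_A$ is isometric on leaves. So the set of leaves crossing an edge $e$ of $T_A$ is the disjoint union, over edges $e'$ of $U_n$ mapping to $e$, of the sets of leaves crossing $e'$. Summing over edge orbits gives $\langle U_n,\mu\rangle=\langle T_A,\mu\rangle$. Each edge of $Y_n$ comes from an arc of length at least $m_n$, so
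$$\langle Y_n,\mu\rangle\le \langle T_A,\mu\rangle/m_n\longrightarrow0 .$$

By projective compactness, we may assume that $Y_n/\lambda_n\to T\in\overline{cv}(A)$ for some $\lambda_n>0$. An element that is hyperbolic in $T$ has translation length at least one in $Y_n$ for large $n$. Hence the $\lambda_n$ are bounded away from zero.

By (T1), $\langle T,\mu\rangle=0$, and so $\Lambda_A\subset L(T)$. This completes the proof of (II). ∎

## 5. The finiteness theorem

**Proposition 5.1.** If $(a_n)$ and $(a_n')$ are $\Lambda$-transitions, there is a vertex $b$ of $\mathcal P$ such that $d(b,a_n)\le1$ and $d(b,a'_n)\le1$ for infinitely many $n$.

*Proof.* Pass to a subsequence on which Proposition 4.1 holds for both sequences. We first find $b_0\ne1$ such that $\{a_n,b_0\}$ and $\{a_n',b_0\}$ are each separable in $F$, for every $n$.

If both sequences satisfy (I), any nontrivial $b_0\in A$ will do.

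Otherwise, let $\mathcal K$ and $\mathcal K'$ be the families from (II), taking the empty family for a sequence that satisfies (I). Lemma 3.1 gives a splitting $Z$ of $A$ in which all members of $\mathcal K\cup\mathcal K'$ are elliptic. Let $b_0$ be the element that Lemma 3.2 assigns to $Z$. For a sequence satisfying (II), the required separability follows from (b), Lemma 3.2 and (c). For a sequence satisfying (I), it holds because $b_0\in A$.

Let $b$ be a rank one free factor of the smallest free factor containing $b_0$. Then $b$ is elliptic in every free splitting in which $b_0$ is elliptic. Lemma 2.1 finishes the proof. ∎

**Observation 5.2.** Let $\Lambda$ be a minimal lamination with $|u_n|_\Lambda\to\infty$. Join each $u_n$ to a fixed vertex $z$ by a path, and suppose these paths have bounded length. Then, along a subsequence, the paths contain a $\Lambda$-transition.

Indeed, we may assume that the paths have equal length, and that at each position $|\cdot|_\Lambda$ either is bounded or tends to infinity. It is bounded at $z$. Take the first position at which it is bounded.

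### Proof of Theorem B

The ball $B(o,r+2)$ is disjoint from $B(x,r)$ and $B(y,r)$. In particular, the vertex $v_i$ in the statement is an interior vertex of the geodesic.

Only finitely many vertices have word length at most $n$. So if the theorem fails, then for each $n$ there is a geodesic $\gamma_n$ from $B(x,r)$ to $B(y,r)$, with a vertex $u_n\in B(o,r)$, such that:

$(\ddagger)$ *Every vertex adjacent to both neighbours of $u_n$ on $\gamma_n$ has word length greater than $n$.*

In particular, $|u_n|\to\infty$. By Lemma 2.2, we may assume that $|u_n|_\Lambda\to\infty$ for a minimal lamination $\Lambda$.

Consider three paths of bounded length starting at $u_n$:

1. follow $\gamma_n$ backwards, then take a geodesic in $B(x,r)$ to $x$;
2. follow $\gamma_n$ forwards, then take a geodesic in $B(y,r)$ to $y$;
3. take a geodesic in $B(o,r)$ to $o$.

Observation 5.2 gives $\Lambda$-transitions $a_n,a_n',a_n''$ on these paths, respectively. For large $n$ they are all different from $u_n$.

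Apply Proposition 5.1 to $(a_n),(a_n'')$, and then to $(a_n'),(a_n'')$. Along a subsequence, both $a_n$ and $a_n'$ lie in $B(o,r+2)$. They therefore lie on $\gamma_n$ itself, on opposite sides of $u_n$.

Now apply Proposition 5.1 to $(a_n),(a'_n)$. One fixed vertex $b$ is within distance one of both, for infinitely many $n$. Since $\gamma_n$ is a geodesic, $a_n$ and $a_n'$ must be the two neighbours of $u_n$ on $\gamma_n$, and $b$ is adjacent to both. This contradicts $(\ddagger)$ once $n\ge|b|$. ∎

## 6. Axes

Call a set of vertices *proper* if it meets each bounded subset of $\mathcal P$ in a finite set.

**Proposition 6.1.** Let $O$ be a nonempty proper quasiconvex set of vertices of $\mathcal P$. There is a connected subgraph $\Gamma\subset \mathcal P$, with proper vertex set, that contains a $\mathcal P$-geodesic between any two points of $O$.

Suppose also that $H\le\mathrm{Out}(F)$ preserves $O$, with finitely many orbits and finite point stabilisers. Then $\Gamma$ can be chosen $H$-invariant, with proper cocompact action.

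*Proof.* Choose an integer $r$ such that every geodesic between points of $O$ lies within $r$ of $O$. Put $s=4r+3$. Call a triple $(o,x,y)\in O^3$ *admissible* if
$$2r+3\le d(o,x),\,d(o,y)\le 6r+3 .$$
For each admissible triple, choose a finite set $E(o,x,y)$ as in Theorem B. We may assume that it lies in $B(o,r+2)$.

Let $V$ be the union of $O$ and all these sets. Then $V$ is proper. For each pair of points of $V$ at distance at most $2s$, choose a geodesic between them. Let $\Gamma$ be the union of these geodesics. Its vertex set is also proper.

Let $v_0,\dots,v_k$ be a geodesic between points of $O$. If $k\le2s$, then $\Gamma$ already contains a geodesic with these endpoints. Otherwise, treat the indices $i=s,\dots,k-s$ in turn.

At index $i$, choose $o,x,y\in O$ within distance $r$ of the current vertices $v_i,v_{i-s},v_{i+s}$, respectively. This triple is admissible. By Theorem B, we can replace $v_i$ by a vertex of $V$ without changing any other vertex. The path remains a geodesic with the same endpoints, so the procedure can continue.

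At the end, $v_s,\dots,v_{k-s}$ lie in $V$. Replace the first and last segments of length $s$ by the chosen geodesics. The resulting geodesic lies in $\Gamma$. Every point of $V$ is within $r+2\le2s$ of $O$, so $\Gamma$ is connected.

In the equivariant case, $H$ acts metrically properly on $\mathcal P$, and there are finitely many orbits of admissible triples. Choose $E$ for one triple in each orbit, and take all translates. There are then finitely many orbits of pairs in $V$ at distance at most $2s$. Choose a geodesic for one pair in each orbit, and again take all translates. The argument above applies unchanged. ∎

The next lemma is Delzant's lexicographic argument, in the form used in [By, §3]. We include the proof to keep track of the exponent.

**Lemma 6.2.** Let $\Gamma$ be a connected hyperbolic graph of bounded valence. There is $k\ge1$ such that $h^k$ has an axis in $\Gamma$ for every automorphism $h$ with $\tau_\Gamma(h)>0$.

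*Proof.* Choose $c$ such that any two bi-infinite geodesics with the same ideal endpoints are at Hausdorff distance at most $c$. Let $R$ bound the number of vertices in a ball of radius $c$. Both constants depend only on $\Gamma$.

The group $\langle h\rangle$ acts freely on vertices. Colour each oriented edge by its $\langle h\rangle$-orbit, and totally order the colours. Distinct edges leaving a vertex have distinct colours. So, among the finitely many geodesics from one vertex to another, exactly one is lexicographically least. Subpaths and $h$-translates of least geodesics are least.

Let $\mathcal G$ be the set of unparametrised oriented geodesics from the repelling point of $h$ to its attracting point, all of whose finite subpaths are least. The least geodesics from $h^{-n}v$ to $h^nv$ stay uniformly close to the orbit of $v$ and pass through a fixed finite ball. A subsequential limit lies in $\mathcal G$, so $\mathcal G$ is nonempty.

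Fix $\gamma\in\mathcal G$, and suppose that $\mathcal G$ has $R^2+1$ distinct members. For each large $n$, choose on each member a vertex within $c$ of $\gamma(-n)$ and a vertex within $c$ of $\gamma(n)$. Two members give the same pair of vertices, so they coincide between those vertices. Some two members do this for infinitely many $n$, and are therefore equal. This is a contradiction.

Thus $h$ permutes a nonempty set of at most $R^2$ oriented geodesics. Take $k=(R^2)!$. ∎

### Proof of Theorem A

We prove (3) first. Let $O$ be an orbit of $H$ in $\mathcal P$. It is proper and quasiconvex, and point stabilisers are finite. Let $\Gamma$ be the graph given by Proposition 6.1. It has bounded valence and is quasi-isometric to $H$. Since $H$ embeds quasi-isometrically in the hyperbolic graph $\mathcal P$, both $H$ and $\Gamma$ are hyperbolic.

The metrics of $\Gamma$ and $\mathcal P$ agree on $O$. Hence $\tau_\Gamma(h)=\tau_{\mathcal P}(h)$ for all $h\in H$. This number is positive when $h$ has infinite order.

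By Lemma 6.2, there is $k$, independent of $h$, such that $h^k$ translates a geodesic $\gamma$ of $\Gamma$. It translates by $\ell=k\tau_{\mathcal P}(h)$. For $v\in\gamma$ and $j\ge1$,
$$d(v,h^{kj}v)\ge\tau_{\mathcal P}(h^{kj})=j\ell .$$
So $\gamma$ is also a geodesic of $\mathcal P$.

Between each pair of consecutive vertices of $\gamma$, insert a proper free factor containing both, and do so $h^k$-equivariantly. By Lemma 2.1, the result is an axis in $\mathcal X$. This proves (3).

If $\phi$ is fully irreducible, then $\langle\phi\rangle$ is convex cocompact by [BF1]. This proves (1). Any other element has a positive power that fixes a vertex of $\mathcal X$, so its translation length is zero. This proves (2). ∎

## 7. Proof of Theorem C

**Part (1).** Join the two boundary points by a bi-infinite quasigeodesic $(o_n)_{n\in\mathbb Z}$ in $\mathcal P$. Its vertex set is proper and quasiconvex. By Proposition 6.1, there are $\mathcal P$-geodesics from $o_{-n}$ to $o_n$ inside a single subgraph with proper vertex set.

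By the Morse lemma, these geodesics stay uniformly close to the quasigeodesic and meet a fixed bounded set. A diagonal subsequence therefore converges to a bi-infinite geodesic with the required endpoints. Lemma 2.1 converts it into a geodesic of $\mathcal X$.

**Part (2).** For a basis $x_1,\dots,x_N$, put
$$\mathcal Z=\{x_i\}\cup\{x_ix_j:i\ne j\}.$$
Each element of $\mathcal Z$ belongs to a basis containing $x_1$, so it lies in $B(x_1,1)$.

For $g\in\mathrm{Out}(F)$, call a word a *piece* if it is a subword of a cyclic permutation of one of the cyclically reduced words $g(z)^{\pm1}$, $z\in\mathcal Z$. We claim that $g$ has a representative $\Phi$ for which each $\Phi(x_i)$ is a product of at most $2N^2+1$ pieces.

Start with any representative $\Phi$. Let $J\subset T_F$ be a minimal finite subtree meeting the axes of all the $\Phi(x_i)$. By minimality, each edge of $J$ separates two of these axes, and so lies on the bridge between them. The bridge between disjoint axes of $\Phi(x_i)$ and $\Phi(x_j)$ lies in one period of the axis of $\Phi(x_ix_j)$. Thus every geodesic in $J$ is labelled by a product of at most $N^2$ pieces.

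After conjugating $\Phi$, we may assume that $1\in J$. Travel from $1$ within $J$ to the axis of $\Phi(x_i)$, then along one period of that axis, and then within $\Phi(x_i)J$ to $\Phi(x_i)$. This proves the claim.

The claim has two consequences.

- **(i)** For each $R$, only finitely many $g$ satisfy $\max_{z\in\mathcal Z}|g(z)|\le R$.
- **(ii)** For a fixed vertex $w$, the cyclically reduced word $g(w)$ is a concatenation of boundedly many pieces. Hence there is $C_w$, independent of $g$ and $\Lambda$, with
$$|g(w)|_\Lambda\le C_w\max_{z\in\mathcal Z}|g(z)|_\Lambda .$$

Now suppose that infinitely many distinct elements $g_n$ move both $x$ and $y$ by at most $r$. Apply (i) to a basis beginning with $y$. After passing to a subsequence, there is $w\in B(y,1)$ with $|g_nw|\to\infty$. By Lemma 2.2, we may assume that $|g_nw|_\Lambda\to\infty$ for a minimal lamination $\Lambda$.

Apply (ii) to a basis beginning with $x$. Along a further subsequence, there is $z\in B(x,1)$ with $|g_nz|_\Lambda\to\infty$.

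We have $g_nz\in B(x,r+1)$ and $g_nw\in B(y,r+1)$. By Observation 5.2, each of these two balls contains a $\Lambda$-transition. Proposition 5.1 then gives $d(x,y)\le2r+4$, a contradiction. ∎
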